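\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Uniform finiteness for braid representations of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $n$-braid representations of a link fall into at most $N(n)$ classes under conjugacy and exchange moves, where $N(n)$ does not depend on the link. We also prove that, for each $n$, a finite list of identities accounts in a single step for all pairs of $n$-braids with the same closure.
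\end{abstract}

\maketitle

\section{Introduction}

Every oriented link $L$ is the closure $\hat b$ of an element $b$ of one of Artin's braid groups $B_n$ \cite{Al}. By Markov's theorem, two such \emph{braid representations} of $L$ differ by conjugacy and (de)stabilization. These moves pass through other braid groups, and do not describe the set of $n$-braids closing to $L$. Birman and Menasco \cite{BM6} showed that this set is a finite union of \emph{exchange classes}, that is, of classes under conjugacy and exchange moves. Shinjo and Stoimenow \cite{SS} proved that an exchange move usually produces infinitely many conjugacy classes, and Ito \cite{It1} determined exactly when it does.

This paper deals with the questions of how many exchange classes there are, and how they arise. The bound of Birman and Menasco depends on the genus of $L$ (see \cite{It2} for a quantitative form). We remove the dependence on $L$ altogether.

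\begin{thm}\label{A}
For every $n$ there is a number $N(n)$ such that the $n$-braid representations of any link fall into at most $N(n)$ exchange classes.
\end{thm}

Together with Ito's result, this gives a dichotomy.

\begin{cor}\label{gap}
The number of conjugacy classes of $n$-braid representations of a link is either infinite or at most $N(n)$.
\end{cor}

The same method describes all coincidences between closures. By a \emph{word} we mean a product of fixed braids and of variable pure braids on bands of parallel strands. An \emph{identity} is a pair of words whose closures are isotopic for all values of the variables (Definition \ref{word}). Stabilizations, flypes and iterated exchange moves are given by identities.

\begin{thm}\label{B}
For every $n$ there is a finite list of identities with the following property. Two braids on at most $n$ strands have isotopic closures if and only if they are conjugate to $w(x)$ and $w'(x)$ respectively, for one identity $(w,w')$ of the list and one value $x$ of its variables.
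\end{thm}

For $n\le3$ both theorems are contained in the classification of closed $3$-braids \cite{BM3}. There a link has at most three conjugacy classes, and the list consists of conjugacy, identities coming from stabilization, and the flype.

For $n\ge4$ we know of no earlier bound independent of the link. The closest result is the Markov theorem without stabilization of Birman and Menasco \cite{MTWS}. It joins two representations by a \emph{sequence} of moves from a finite set. The length of the sequence is not bounded in terms of $n$, so the theorem does not limit the number of classes that can be reached. We use it as an input. Theorem \ref{B} replaces the sequence by one step, and so gives for every $n$ a statement of the same form as for $3$-braids. Our proofs use compactness, and yield neither a value of $N(n)$ nor an explicit list.

The idea is that a long $n$-braid consists of boundedly many long blocks, joined in a bounded way. Parallel blocks can be merged by exchange moves, and we show that the blocks which remain are determined by the link. For this we use the principle that a simple essential surface cannot cross a long product, which goes back to \cite{Ha,BS,Li}.

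\section{Preliminaries}

\subsection{Braids and level surfaces}

We regard a closed braid as an oriented link $L\subset S^3$ transverse to the disc pages of an axis $A$, and write $X$ for the exterior of $L$. A \emph{level curve} is a simple closed curve in a page that misses $L$ and encloses at least one strand. A \emph{level surface} is a compact connected subsurface of a page that misses $L$ and is bounded by level curves. We call its boundary components \emph{holes}. All strands cross a page in the same direction, and therefore:
\begin{itemize}
\item[(L)] Every non-contractible simple closed curve in a level surface has non-zero linking number with $L$. With the boundary orientation, exactly one hole links $L$ positively. Disjoint level curves have linking number zero.
\end{itemize}

Let $\Mod(Z)$ be the mapping class group of a compact planar surface $Z$, with the boundary fixed pointwise. An embedding of $Z$ as a level surface in the $n$-punctured disc gives a homomorphism $e\colon\Mod(Z)\to B_n$. Up to a fixed conjugation, $e(x)$ is a pure braid on bands of parallel strands, with full twists allowed in the bands.

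\begin{dfn}\label{word}
Let $x=(x_1,\dots,x_r)$ be variables, $x_j$ ranging over $\Mod(Z_j)$. A \emph{word} $w(x)$ is a finite product of fixed elements of $B_n$ and of factors $e(x_j)^{\pm1}$, where $e$ may change from factor to factor. An \emph{identity} is a pair of words, possibly in different braid groups, such that $w(x)$ and $w'(x)$ have isotopic closures for all $x$.
\end{dfn}

A \emph{diagram} $(b,\cU)$ is a closed braid $b$ with a finite set $\cU$ of level surfaces in distinct pages. For $f=(f_U)\in\prod_{U\in\cU}\Mod(U)$, let $b(f)$ be the braid obtained by inserting $f_U$ at $U$. Its exterior arises from that of $b$ by cutting along each $U$ and regluing by $f_U$. Let $D$ be the level surface consisting of a page minus a collar and small discs around the strands. Every braid with the permutation of $b$ has the form $b(f)$ for the diagram $(b,\{D\})$.

\subsection{Exchange moves and templates}

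Let $\alpha\in B_n$ involve only the strands $1,\dots,s+k$, let $\beta\in B_n$ involve only the strands $s+1,\dots,n$, and let $\tau$ be the full twist on the strands $s+1,\dots,s+k$. Consider the move
\begin{equation}\label{exch}
\alpha\beta\ \longleftrightarrow\ \alpha\tau\beta\tau^{-1}.
\end{equation}
For $s=1$ and $k=n-2$ this is the \emph{exchange move}, in the form used in \cite{SS,It1}. The general move \eqref{exch} is a composite of exchange moves and conjugations: one passes the left strands across the right ones a pair at a time (see \cite[\S3.3]{Dy}).

A \emph{block-strand diagram} is a closed braid in which finitely many blocks $D^2\times I$ are left to be filled with arbitrary braids. A \emph{template} is a pair of such diagrams with an isotopy carrying one to the other, blocks to blocks, and thereby each filling to the corresponding filling.

\begin{thm}[Birman--Menasco \cite{MTWS}]\label{mtws}
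For every $n$ there is a finite set of templates such that any braid on at most $n$ strands can be joined to any minimal braid with the same closure by conjugations and moves given by these templates.
\end{thm}

\subsection{Sequences and the curve graph}

Fix a non-principal ultrafilter on $\mathbb N$. In the proofs of the two theorems, except in \S\ref{Sann}, braids, surfaces and mapping classes are tacitly \emph{sequences} indexed by $i\in\mathbb N$. An assertion about them is meant for all $i$ in some set of the ultrafilter. An object is \emph{fixed} if it does not depend on $i$. A number is \emph{bounded}, or is $O(p)$, if it is at most a fixed constant, or a fixed multiple of $p$. A sequence with finitely many values is fixed. The number of strands is always bounded.

Let $U$ be a fixed planar surface with at least four holes. Two essential arcs or non-peripheral curves in $U$ are \emph{near} if their distance in the arc and curve graph is bounded. This holds if their intersection number is bounded. The graph is quasi-isometric to the curve graph, which for four holes means the Farey graph.

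\begin{lem}\label{fact}
Let $g\in\Mod(U)$, and let $g\delta$ be near $\delta$ for a fixed curve $\delta$. Then $g=g_1\cdots g_l\,s$, where $l$ and $s$ are fixed, and each $g_j$ is supported in a fixed essential subsurface with fewer holes than $U$.
\end{lem}

\begin{proof}
Take a path $\delta=\delta_0,\dots,\delta_d=g\delta$ of fixed length in the curve graph. The stabilizer of a curve has finitely many orbits on its neighbours. By induction, $\delta_j=k_0\cdots k_{j-1}\varepsilon_j$, with $\varepsilon_j$ fixed and $k_j\varepsilon_j=\varepsilon_j$. Hence $g=k_0\cdots k_d\,s$ with $s$ fixed. Each $k_j$ is a product of two maps supported on the two sides of $\varepsilon_j$.
\end{proof}

\begin{lem}\label{axis}
Let $h$ be a mapping class of infinite order of the interior of $U$. If $h\delta$ is near $\delta$ and $h\delta'$ is near $\delta'$, then $h^j\delta'$ is near $\delta$ for a suitable sequence of integers $j$.
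\end{lem}

\begin{proof}
The curve graph is hyperbolic, and the stable translation lengths of pseudo-Anosov maps have a positive lower bound depending only on the surface \cite{MM1}. So if $h$ is pseudo-Anosov, the two orbits are uniform quasi-geodesics with the same ends, and the claim follows.

Otherwise a bounded power $h^k$ preserves a proper essential subsurface $Z$, and is pseudo-Anosov on it, or twists it if $Z$ is an annulus. Increase $k$ by a bounded factor, so that $h^k$ moves each point of the curve graph of $Z$ by more than the constant of the bounded geodesic image theorem \cite{MM2}. A geodesic from $\delta$ to $h^k\delta$ then contains a curve missing $Z$. Thus $\delta$ is near $\partial Z$, and so is $\delta'$.
\end{proof}

\subsection{Systems}

A \emph{system} $\cU$ for a braid is a finite set of disjoint surfaces in the interior of $X$, its \emph{members}, which is isotopic to a set of level surfaces in distinct pages. Cutting $X$ open along them gives a connected manifold $M=X|\cU\subset S^3$. Each member $U$ leaves one boundary component $U^+\cup U^-$.

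The \emph{pattern} of $M$ consists of the curves $\partial U$ and of two oriented meridians on each component of $\partial X$. It cuts $\partial M$ into \emph{faces}. By (L) the faces are incompressible. If $L$ is non-split then $M$ is irreducible, since no member lies in a ball in $X$.

A \emph{product region} is a submanifold $Z\times[0,1]\subset M$ that meets $\partial M$ in its ends, these being $\pi_1$-injective subsurfaces of faces, other than discs. A \emph{slide} is the homeomorphism $g\times\mathrm{id}$ of such a region, $g\in\Mod(Z)$, extended by the identity. We note:
\begin{itemize}
\item[(T)] If such a subsurface $Z$ is the horizontal boundary of a twisted $I$-bundle in $M$, then $Z$ is an annulus.
\end{itemize}
Indeed, the covering involution reverses the orientation of $Z$ and is homotopic in $M$ to the inclusion. So equally many holes link $L$ positively and negatively, and (L) applies.

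A member $U$ is \emph{absorbed} if some product region has as one end $U^+$ or $U^-$ less a collar, and has its other end in a face not belonging to $U$. A member with at least four holes is \emph{cyclic} if some product region has as ends $U^+$ and $U^-$ less collars. This region closes up in $X$ to a bundle with fibre $U$, whose monodromy we denote by $h$.

\begin{dfn}
A system is \emph{tame} if $M$, with its pattern, is homeomorphic to a fixed manifold with pattern. A choice of such homeomorphisms is a \emph{marking}.

The system $\cU$ \emph{dominates} $\cY$ if $\cY$ is isotopic to a set of level surfaces lying in parallel copies $U\times\{t\}\subset U\times I$ of members of $\cU$.

The \emph{complexity} of a system is the list of the numbers of holes of its members, in decreasing order. These lists are well-ordered lexicographically. A tame system is \emph{minimal} if it dominates no tame system of smaller complexity.
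\end{dfn}

For a fixed diagram $(b,\cU)$, the system $\cU$ is tame for $b(f)$ and has an obvious marking. In particular $\{D\}$ is tame. It dominates every system for the braid. Domination is transitive, so every tame system dominates a minimal one.

Given a marking and a fixed reference gluing, the gluing of $U^+$ to $U^-$ that restores $X$ is an element $f_U\in\Mod(U)$. If $f_U$ is fixed, then $U$ can be deleted and the system stays tame. This applies to an absorbed member, since composing the marking with a slide makes $f_U$ trivial. Likewise, if $f_U$ is fixed up to twists along the holes, then $U$ can be replaced by annuli along its holes. This applies to a pair of pants. So a minimal system has no absorbed members and no pairs of pants.

\begin{proof}[Proof of Corollary \ref{gap}]
By \cite{It1}, iterating an exchange move gives infinitely many conjugacy classes unless $\tau$ commutes with $\alpha$ or with $\beta$. In that case the move preserves the conjugacy class. So if there are finitely many conjugacy classes, each is a whole exchange class, and Theorem \ref{A} applies.
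\end{proof}

The proof of Theorems \ref{A} and \ref{B} occupies \S\S\ref{Sfix}--\ref{Ssplit}. Its main step is the following.

\begin{pro}\label{main}
Let two braids have isotopic non-split closures, and let $\cY$, $\cY'$ be minimal systems for them. Then an orientation preserving homeomorphism of $S^3$ carries one closure to the other, and $\cY$ to $\cY'$.
\end{pro}

\section{Surfaces in a fixed manifold}\label{Sfix}

In this section $M$ is fixed and irreducible. It is either $X|\cU$ with $\cU$ non-empty, or a \emph{pinched product}: $U\times I$ with the intervals of $\partial U\times I$ collapsed, having two faces. Remove a neighbourhood of the pattern from $M$, and double along the faces. The result $V$ is irreducible and has at least two boundary tori, which are therefore incompressible. By the torus decomposition and Thurston's theorem \cite{Jo,Th}, the JSJ tori cut $V$ into hyperbolic and Seifert pieces.

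For a two-sided incompressible surface $G\subset V$ and a loop $\gamma$, let $\ell_G(\gamma)$ be the least number of intersections with $G$ of a loop homotopic to $\gamma$. This is the translation length of $\gamma$ on the tree dual to the lifts of $G$ to the universal cover.

A \emph{corner} of a properly embedded surface $F\subset M$ is a point where $\partial F$ crosses the pattern. Suppose an arc of $F$ and an arc in a face bound a disc with interior disjoint from $F$, and the first arc does not cut off from $F$ a disc without corners. Pushing the face across the disc is a \emph{face compression}. It cuts $F$ along the arc.

\begin{lem}\label{compress}
Let $F\subset M$ be two-sided and incompressible, with a corner on each component. Let the number of corners and $-\chi(F)$ be $O(p)$. After $O(p)$ face compressions, each followed by discarding components without corners, we reach a surface $F'$ whose double $G\subset V$ is incompressible. Moreover $|\chi(G)|=O(p)$, and for each essential simple closed curve $\gamma$ in a face $\Phi$,
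\begin{equation}\label{len}
\ell_G(\gamma)=i(\gamma,\partial F'\cap\Phi).
\end{equation}
\end{lem}

\begin{proof}
Each step raises $\chi$ by at least $1$, since discarded components are not discs. As $\chi$ never exceeds the number of corners, after $O(p)$ steps no face compression is left. The usual outermost arc argument then shows that $G$ is incompressible. Its Euler characteristic is $2\chi(F')$ minus the number of corners.

A lift $\tilde\Phi$ to the universal cover is fixed pointwise by a lift of the reflection of $V$. A lift $\tilde G$ of a component of $G$ that meets $\tilde\Phi$ is invariant under this map. If $\tilde G\cap\tilde\Phi$ were disconnected, a path in $\tilde G$ between two adjacent components, together with its mirror image, would be a loop crossing one of them once. But $\tilde G$ is simply connected. So if $\gamma$ is in minimal position in $\Phi$, its lift crosses each $\tilde G$ at most once. This gives \eqref{len}.
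\end{proof}

From here on $G$ is such a double. It has no closed components and no disc components. The area estimate in the next proof is of the kind used in \cite{Ag}.

\begin{lem}\label{linear}
If a fixed loop $\gamma$ lies in a hyperbolic piece or a JSJ torus of $V$, then $\ell_G(\gamma)=O(|\chi(G)|)$.
\end{lem}

\begin{proof}
Discard boundary parallel annuli, and isotope $G$ to meet each piece in an essential surface.

Let $\gamma$ lie in a hyperbolic piece $H$. We have $\ell_G(\gamma)\le\ell_{G\cap H}(\gamma)$. Straightening an ideal triangulation homotopes $G\cap H$ to a mapped surface of area at most $2\pi|\chi(G)|$. Take a fixed solid torus in $H$ foliated by curves homotopic to $\gamma$. By averaging, one of them meets the mapped surface in $O(|\chi(G)|)$ points, counted with multiplicity. A lift of this curve has odd intersection number with each lift of $G\cap H$ on the axis of $\gamma$ in the dual tree, and the homotopy does not change these numbers. So there are at least $\ell_{G\cap H}(\gamma)$ intersection points.

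Now let $\gamma$ lie in a torus $T$ between Seifert pieces, and let $G\cap T$ consist of $k$ curves of slope $s$. In an adjacent piece with base orbifold of negative Euler characteristic, $G$ is vertical or covers the base. So $k\cdot i(s,\varphi)=O(|\chi(G)|)$ for the fibre $\varphi$. The fibres on the two sides differ, which bounds $k\cdot i(s,\gamma)$. The one remaining case is that a side is the twisted $I$-bundle over the Klein bottle. Then $s$ is one of its two fibre slopes, and both differ from the fibre of the other side. So again $k=O(|\chi(G)|)$.
\end{proof}

\begin{lem}\label{test}
Let $M=X|\cU$, and let $U\in\cU$ be a member that is not absorbed.
\begin{enumerate}
\item If $U$ has at least four holes and is not cyclic, then each of $U^\pm$ contains a fixed non-peripheral curve $\gamma^\pm$ with $\ell_G(\gamma^\pm)=O(|\chi(G)|)$.
\item Let $U$ be an annulus with core $\lambda$, and let $\ell_G(\lambda)>0$. Then every fixed curve $\gamma$ on the torus $T=U^+\cup U^-$ satisfies $\ell_G(\gamma)=O(|\chi(G)|+\ell_G(\lambda))$.
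\end{enumerate}
\end{lem}

\begin{proof}
(1) Let the JSJ tori meet the faces minimally. Lemma \ref{linear} supplies $\gamma^+$ unless $U^+$, less a collar, lies in a Seifert piece. It is then horizontal there, and the faces cut the piece into $I$-bundles. By (T), the bundle in $M$ adjacent to $U^+$ is a product region ending in another face. So $U$ is absorbed or cyclic, contrary to assumption. The same holds for $U^-$.

(2) A neighbourhood $W\subset V$ of $U^+$, $U^-$ and the two adjacent boundary tori is the product of $\lambda$ with a four-holed sphere. Its frontier tori are incompressible, because $M$ is irreducible and $\partial M\ne T$. So we may take $W$ to be a union of fibres in a Seifert piece. Let $\Sigma$ be the part of this piece outside $W$ that adjoins the frontier torus $T'\subset M$. Let the JSJ tori meet the other faces minimally.

If another face meets $\Sigma$, it does so in vertical annuli, since it misses $T'$. A vertical annulus from $T'$ to the nearest one then shows that $U$ is absorbed. Hence $\Sigma$ lies in the interior of $M$, and its other boundary components are JSJ tori. Its base is orientable, as $S^3$ contains no Klein bottle.

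Thus $\lambda$ is central in $\pi_1\Sigma$. This group acts by translations on the axis of $\lambda$ in the dual tree, and so $\ell_G$ is the absolute value of a homomorphism $\pi_1\Sigma\to\mathbb Z$. In $H_1(\Sigma;\mathbb Q)$, the curve $\gamma$ is a fixed combination of $\lambda$ and of curves on the other boundary tori. Lemma \ref{linear} applies to the latter.
\end{proof}

\section{Proof of Proposition \ref{main}}\label{Smain}

In this section the closures are non-split.

\begin{lem}\label{loose}
Let $\cU$ be a marked tame system without absorbed members or pairs of pants. Let $\cY$ be a tame system without absorbed members, lying in levels of $\cU\times I$ and not isotopic to $\cU$. Then there is $U\in\cU$ such that all members of $\cY$ in $U\times I$ have fewer holes than $U$, and one of the following holds.
\begin{itemize}
\item[(a)] $U$ is an annulus and $f_U$ is fixed.
\item[(b)] $U$ is not cyclic, and some curve $\delta\subset U$ is near the fixed curves of both $U^+$ and $U^-$.
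\item[(c)] $U$ is cyclic, and some curve $\delta\subset U$ is near $h\delta$.
\end{itemize}
In cases \textup{(b)} and \textup{(c)}, $\delta$ is also near each non-peripheral hole of each member of $\cY$ in $U\times I$.
\end{lem}

We call such a member $U$ \emph{loose for} $\cY$.

\begin{proof}
Call $U$ \emph{occupied} if $U\times I$ contains a member of $\cY$ with as many holes as $U$. We may take this member to be $U$ itself. It is the only one in $U\times I$, since a neighbour would be absorbed. So some member of $\cU$ is unoccupied. Let $C$ be the union of the holes of the unoccupied members. We pinch their products $U\times I$, so that all levels have boundary $\partial U$.

\emph{Step 1: a surface.} Let $Q=X|\cY$. Both $Q$ and $Q\setminus C$ are irreducible. In a fixed model of $Q$, choose a fixed oriented incompressible surface $F$, without spheres, dual to a class in $H^1(Q)$ with value $1$ on all meridians of $L$. A component of $C$ does not link the holes of $\cY$. So the class takes on it the value of its linking number with $L$, which is non-zero.

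Isotope $F$ relative to its boundary so that $p=|F\cap C|$ is minimal. Then $p>0$, though $p$ need not be bounded. Minimality implies:
\begin{itemize}
\item[$(*)$] $F\setminus C$ is incompressible in $Q\setminus C$. For unoccupied $U$, all arcs in which $F$ meets a surface with boundary $\partial U$ and interior in $Q\setminus C$ are essential in that surface.
\end{itemize}

\emph{Step 2: cutting.} We use the following observation. In a planar surface with at least four holes, a set of disjoint arcs and circles with $e$ endpoints has intersection number at most $e$ with some non-peripheral curve. If the set contains a non-peripheral circle, take it. If it contains an essential arc, take a non-peripheral boundary curve of a neighbourhood of the arc and the holes it meets. Otherwise any curve will do.

Let $U$ be unoccupied, and let $Y_1,\dots,Y_k$ be the members of $\cY$ in $U\times I$, in order. Cut $Q$ along levels $\Lambda_j^-$ and $\Lambda_j^+$ just below and above each $Y_j$. If $k=0$, cut along $U$.

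There is a non-peripheral curve $\gamma_j\subset U$ that meets the arcs of both $F\cap\Lambda_j^\pm$ in $O(p)$ points. Any non-peripheral hole of $Y_j$ has this property, because $F$ has a fixed number of corners. If $Y_j$ has no such hole, it is a peripheral annulus, and we apply the observation to the large component of its complement in its level.

Do this for all unoccupied members. Among the pieces are a copy of $M=X|\cU$ and pinched products between $\Lambda_j^+$ and $\Lambda_{j+1}^-$. By $(*)$ we can remove trivial circles of intersection with the cutting levels, leaving the arcs unchanged. The surface $F\setminus C$ has Euler characteristic $\chi(F)-p$, and is cut along $O(p)$ arcs and some essential circles. So in $M$ and in each product, the components with corners satisfy the hypotheses of Lemma \ref{compress}. We apply that lemma to each of these pieces.

\emph{Step 3: following the arcs.} Choose an unoccupied $U$ for which $|F\cap\partial U|=2q$ is largest. Then $p=O(q)$. By $(*)$, each face that is a copy of $U$ carries exactly $q$ essential arcs, at every stage of the face compressions.

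Suppose $U$ has at least four holes. The $q$ arcs fall into at most $r$ isotopy classes, with $r$ fixed, so some class contains at least $q/r$ of them. A compression changes at most two arcs, and the new arcs can be made disjoint from the old. Hence any $\lceil q/2r\rceil$ consecutive compressions move the arcs a distance at most $3$. There are $O(q)$ compressions, so on each face the final arcs are near the initial ones. Note also that a curve meeting the $q$ arcs in $O(p)$ points meets one of them boundedly often, and so is near them.

In particular, the arcs on $\Lambda_j^-$ and on $\Lambda_j^+$ are near $\gamma_j$. Consider next the product between $\Lambda_j^+$ and $\Lambda_{j+1}^-$. By the observation, some curve meets $\partial F'$ at most $2q$ times on one face. By \eqref{len}, its parallel copy does so on the other face. It follows that the arcs on all the cutting levels of $U$ are near one another, and near all the $\gamma_j$.

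If $U$ is not cyclic, Lemma \ref{test}(1) and \eqref{len} show that these arcs are near the fixed curves $\gamma^\pm$. This is (b). If $U$ is cyclic, choose $\delta\subset U^+$ meeting $\partial F'$ at most $2q$ times. By \eqref{len}, so does the curve at the other end of the product region. This is (c).

Finally let $U$ be an annulus, so that $k=0$. By $(*)$, no compression joins two different arcs in $U^\pm$. One that joins an arc to itself does not change its isotopy class relative to the endpoints, since $F$ is two-sided. So $\partial F'$ contains a meridian $\mu$ of the solid torus removed around $U$. We have $\mu=\mu_0+m\lambda$, where $\mu_0$ is fixed and $f_U$ is the $\pm m$-th power of the twist. Now $\ell_G(\mu)=0$, and $\ell_G(\lambda)=q$ by \eqref{len}. On this torus $\ell_G$ is the absolute value of a homomorphism. Lemma \ref{test}(2) therefore gives
\[
|m|\,q=\ell_G(\mu_0)=O(p)=O(q).
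\]
So $m$ is bounded, which is (a).
\end{proof}

In case (c), a slide in the product region of $U$ changes the marking so that $\delta$ is near the fixed curves of both $U^+$ and $U^-$. It affects no other face. So in both (b) and (c) we may assume that $f_U$ moves fixed curves a bounded distance.

\begin{lem}\label{subdiv}
In cases \textup{(b)} and \textup{(c)}, let $Y_1,\dots,Y_k\subset U$ be boundedly many level surfaces with fewer holes than $U$, whose non-peripheral holes are near $\delta$. Then $U$ can be replaced by level surfaces in $U\times I$ with fewer holes than $U$, including $Y_1,\dots,Y_k$ in this order, so that the system stays tame.
\end{lem}

\begin{proof}
Identify $U$ with a fixed surface through the marking of one face, so that the marking of the other differs by $f_U$. Write $Y_j=t_j(Y_j^0)$ with $Y_j^0$ fixed, taking $t_j=1$ for a peripheral annulus. Each $t_j$ moves fixed curves a bounded distance.

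Apply Lemma \ref{fact} to $t_1,\ t_1^{-1}t_2,\ \dots,\ t_k^{-1}f_U$, and move the fixed factors to the right. We obtain $f_U=g_1\cdots g_l\,s$, with $g_m$ supported in a fixed subsurface $Z_m$. After inserting trivial factors, the $Y_j$ occur among the surfaces $g_1\cdots g_{m-1}(Z_m)$. Place these surfaces in successive levels.

The map that equals $g_1\cdots g_m$ between levels $m$ and $m+1$ is a homeomorphism from $U\times I$ cut along the fixed $Z_m$ to $U\times I$ cut along the new surfaces. At the two ends it agrees with the markings, up to the fixed element $s$.
\end{proof}

The next proof has the form of Newman's diamond lemma.

\begin{lem}\label{unique}
Two minimal systems $\cY$, $\cW$ dominated by one tame system $\cU$ are isotopic.
\end{lem}

\begin{proof}
We use induction on the complexity of $\cU$. A pair of pants can be replaced by three annuli, and an absorbed member can be deleted. The result still dominates $\cY$ and $\cW$. (An annulus absorbed into $\partial X$ carries no member of a minimal system.) So assume that $\cU$ has no such members.

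A loose member can be deleted or subdivided, so a system having one is not minimal. Hence, if $\cU$ is minimal, both $\cY$ and $\cW$ are isotopic to it by Lemma \ref{loose}.

Otherwise there is a member $U$ loose for $\cY$, and a member $U'$ loose for $\cW$. Delete $U$, or subdivide it by Lemma \ref{subdiv}, including among the new members annuli along $\partial U$. This gives a simpler tame system $\cU_1$ that dominates $\cY$. In the same way $U'$ gives $\cU_2$, which dominates $\cW$. By induction, it suffices to find either a tame system dominated by both $\cU_1$ and $\cU_2$, or a simpler tame system dominating both $\cY$ and $\cW$.

If $U\ne U'$, make both changes at once. So let $U=U'$. In case (a), $\cU_1=\cU_2$. In case (b), the two curves $\delta$ are near each other, and Lemma \ref{subdiv} applies to the members of $\cY$ and $\cW$ together.

In case (c), suppose first that $h$ has infinite order on the interior of $U$. Pushing the members of $\cW$ in $U\times I$ around the bundle $j$ times is an isotopy of $\cW$, and replaces them by their images under $h^j$. By Lemma \ref{axis} we can thus make the two curves $\delta$ near each other, and finish as before.

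Suppose finally that $h$ has finite order. There are finitely many such classes up to conjugation by $\Mod(U)$. So after a slide, $f_U$ is fixed up to twists along the holes. Replacing $U$ by annuli along $\partial U$ then gives a tame system, dominated by both $\cU_1$ and $\cU_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
For each index $i$, join the two braids by a chain of template moves, using Theorem \ref{mtws}. The length of the chain may grow with $i$. Call a braid of the $i$-th chain \emph{good} if some orientation preserving homeomorphism of oriented links carries the $i$-th term of $\cY$ to a system for that braid. The first braid is good. If the last one is good, we conclude by Lemma \ref{unique}, applied to its system $\{D\}$.

Otherwise choose for each $i$ a step of the chain from a good braid $b_1$ to a braid $b_2$ that is not good. The template of this step is fixed, and so are the permutations of the braids in its blocks. Take in each block a cross-section, less small discs around the strands. These form a tame system for $b_1$, which the isotopy of the template carries to a system for $b_2$.

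Let $\cW$ be a minimal system dominated by it. Then $\cW$ is also carried to a system for $b_2$. Both $\cW$ and the image of $\cY$ are minimal systems for $b_1$, and so are dominated by its system $\{D\}$. By Lemma \ref{unique} they are isotopic. Thus $b_2$ is good, a contradiction.
\end{proof}

\section{Slides and exchange moves}\label{Sann}

This section concerns a single braid. The argument adapts the proof of the composite braid theorem \cite{BM4,Dy}. We refer to \cite{BF} for braid foliations.

\begin{pro}\label{annulus}
Let two level curves $c_1,c_2$ of a closed braid $b$ bound an annulus $R\subset X$. Let $b'$ arise from $b$ by inserting opposite Dehn twists at $c_1$ and $c_2$. Then $b$ and $b'$ lie in the same exchange class.
\end{pro}

\begin{proof}
We use induction on $v=|R\cap A|$. Since $c_1$ and $c_2$ have linking number zero, we can make $R$ transverse to the pages near its boundary, and generic elsewhere. The regular leaves of $R$ are circles, and arcs with both ends on $A$. A circle encloses strands exactly when it is a core of $R$.

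Cut $R$ along one circle from each maximal family of cores. Twisting at the ends of the pieces in turn has the required total effect, and each step leaves the later pieces and their foliations intact. So we may assume that cores occur only in two collars of $\partial R$.

The remaining circles are removed by the usual surgery \cite[proof of Lemma 1.3]{BF}, which does not increase $v$. This surgery is unavailable only when a trivial circle touches itself from outside and splits into two parallel cores. In that case $c_1$ and $c_2$ are isotopic through level curves, and $b'$ is conjugate to $b$. The same holds if $R$ has no singularities.

Otherwise each collar ends in a saddle, where its circle merges with an arc. Shortening the collars, we view each of these two events as a \emph{passage}: the disc bounded by $c_j$, with its $k$ strands, crosses an arc of $R$.

If $v=2$, each page contains one arc, and the two passages cross it in opposite directions. Then $b$ and $b'$ are the two sides of \eqref{exch}.

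Let $v>2$, and cap off $R$ to a sphere. The saddles between two arcs give a decomposition of the sphere into quadrilaterals. Its vertices are the points of $R\cap A$, and its edges are the families of arcs between such saddles. Every valence is at least $2$, and
\begin{equation}\label{euler}
\sum_x\,\bigl(4-\operatorname{val}(x)\bigr)=8.
\end{equation}
Call an edge \emph{marked} if a passage occurs on it.

Events on opposite sides of an arc can be made to occur in either order, by an isotopy through closed braids that keeps $c_1$ and $c_2$ level. This changes neither the conjugacy class of $b$ nor that of $b'$.

\emph{Case 1: some vertex $x$ of valence $2$ has no marked edge.} The arcs from $x$ to its two neighbours cut off two regions of the pages, during complementary time intervals. Moving one region past the other along $A$ is a move \eqref{exch}. Afterwards an arc at $x$ cuts off an empty half-disc, and an isotopy of $R$ lowers $v$ by $2$ (see \cite{BM4} and \cite[\S2.4]{BF}). The arcs at $x$ miss the discs bounded by $c_1$ and $c_2$. So these discs stay level, and the same move applies to $b'$. We conclude by induction.

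\emph{Case 2: some vertex $x$ of valence $3$ has no marked edge.} A saddle lies on opposite sides of $R$ as seen from the arcs before it and the arcs after it. Since $3$ is odd, some edge at $x$ has its two saddles on opposite sides of its arcs. Interchanging their order lowers the valence of $x$ to $2$ (the change in foliation of \cite[\S2.1]{BF}). This is Case 1.

\emph{Case 3: neither holds.} At most four vertices lie on marked edges. By \eqref{euler} there are exactly four, all of valence $2$, and the two marked edges are disjoint. Let one of them join $x$ to $u$, and let $u'$ be the other neighbour of $x$. Both saddles of this edge involve an arc ending at $u'$, so they lie on the side containing $u'$. Let $H$ be the other side. Reversing time if necessary, assume that the passage enters $H$.

Keep the disc waiting outside $H$, close to $u$, until just after the saddle that ends the edge. Postpone until then all events in $H$ that follow the passage. The part of the arc near $u$ now belongs to the next edge at $u$, which does not end at $x$. Let the disc cross there, and then carry out the postponed events. This only reorders events with disjoint supports, and it leaves the decomposition unchanged. Now $x$ is as in Case 1.
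\end{proof}

Let $(b,\cU)$ be a diagram. A slide of $X|\cU$ transforms any gluing $f$ into a gluing $f'$ with the same closure. It does so by inserting $g$ at one end of the product region and $g^{-1}$ at the other. As $g$ is a product of Dehn twists, we obtain:

\begin{cor}\label{slide}
If $f'$ arises from $f$ by a slide, then $b(f)$ and $b(f')$ lie in the same exchange class.\qed
\end{cor}

\section{The case of non-split links}\label{Snon}

A \emph{substitution} $f=S(x)$ expresses each $f_U$ as a word in new variables. Here words are defined as in Definition \ref{word}, with $\Mod(U)$ in place of $B_n$. Substitutions can be composed, and $b(S(x))$ is a word. The effect of a slide in a fixed product region is a substitution, with $g$ as an additional variable.

\begin{lem}\label{reduce}
Let $(b,\cU)$ be a fixed diagram and $f$ a sequence. Suppose that $\cU$ has an absorbed member, a pair of pants, or a member satisfying \textup{(a)}, \textup{(b)} or \textup{(c)} of Lemma \ref{loose}. Then there are a fixed diagram $(b_1,\cU_1)$ of smaller complexity and a fixed substitution $S$ such that:
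\begin{enumerate}
\item $f=S(f_1,y)$ for some sequences $f_1$, $y$;
\item for all values of the variables, $b(S(f_1,y))$ and $b_1(f_1)$ lie in the same exchange class.
\end{enumerate}
\end{lem}

\begin{proof}
If $U$ is absorbed, make $f_U$ trivial by a slide, and delete $U$. The variable $y$ records the slide, and Corollary \ref{slide} gives (2). For a pair of pants, write $f_U$ as a product of twists along the holes. In case (a), make $f_U$ a part of $b$. In case (b), and in case (c) after a slide, write $f_U=g_1\cdots g_l\,s$ by Lemma \ref{fact}. Make $s$ a part of $b$, and replace $U$ by the supports of the $g_j$.
\end{proof}

If the closure is non-split and $\cU$ is not minimal, the hypothesis holds by Lemma \ref{loose}. So finitely many such reductions lead to a diagram whose system is minimal.

\begin{lem}\label{joh}
Let $M=X|\cU$ be fixed and irreducible. There are finitely many product regions in $M$, and a subgroup of finite index in the mapping class group of $M$ with its pattern, with the following property. Each element of the subgroup agrees on $\partial M$ with a product of slides, one in each region.
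\end{lem}

\begin{proof}
Thicken the pattern curves to annuli. The faces are incompressible, and each curve adjoins two different faces. So we get a complete and useful boundary pattern in the sense of Johannson. By \cite[Corollary 27.6]{Jo}, the twists along admissible essential annuli and tori generate a subgroup of finite index. Twists along tori act trivially on $\partial M$.

Each such annulus is admissibly isotopic into the characteristic submanifold \cite{Jo}. Suppose it lies in an $I$-bundle over a surface of negative Euler characteristic. Then it is vertical, and the bundle is a product region by (T). So the twist is a slide in this region.

In the other components, the boundary curves of admissible annuli lie in finitely many isotopy classes, which can be realized disjointly from each other and from the regions just found. Choose one annulus for each pair of classes that occurs, push its boundary into faces, and take its neighbourhood as a product region. The slides in all these regions commute on $\partial M$, which gives the claim.
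\end{proof}

\begin{pro}\label{param}
Let $(b,\cU)$, $(b',\cU')$ be fixed diagrams, and let $b(f)$, $b'(f')$ have isotopic closures. Then there are fixed substitutions $S$, $S'$ and a sequence $x$ with $f=S(x)$ and $f'=S'(x)$, such that $(b\circ S,\ b'\circ S')$ is an identity.
\end{pro}

\begin{proof}[Proof for non-split closures]
By Lemma \ref{reduce} we may assume that both systems are minimal. Proposition \ref{main} gives a sequence of homeomorphisms between the fixed manifolds $M=X|\cU$ and $M'=X'|\cU'$. They respect the patterns and transform the gluing $f$ into $f'$.

Write them as $H\circ t$, with $H$ fixed and $t$ in the subgroup of Lemma \ref{joh}. The map $t$ transforms $f$ into $S_0(f,z)$, where $S_0$ is a fixed composite of slides. The map $H$ transforms gluings by a fixed substitution $S_H$. Thus
\begin{equation}\label{match}
f'=S_H\bigl(S_0(f,z)\bigr).
\end{equation}
For all values of the variables, the slides and $H$ descend to homeomorphisms between the link exteriors. These preserve the orientation and the oriented meridians. So $b(f)$ and $b'(S_H(S_0(f,z)))$ form an identity.
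\end{proof}

\begin{proof}[Proof of Theorem \ref{A} for non-split links]
Suppose that for each $i$ some non-split link $L_i$ has more than $i$ exchange classes of $n$-braids. Choose a sequence of $n$-braid representations, and reduce it to $b(f)$ with $\cU$ minimal.

There are countably many pairs consisting of a diagram $(b',\cU')$ on $n$ strands and a substitution $S$ that expresses gluings of $\cU'$ by gluings of $\cU$. Enumerate them. Choose an $n$-braid representation of $L_i$ that is not in the exchange class of the $i$-th term of $b'(S(f))$, for any of the first $i$ pairs.

Reduce this new sequence, within its exchange classes, to $b'(f')$ with $\cU'$ minimal. Then \eqref{match} holds. The map $H$ carries product regions to product regions, so $f'$ arises from $S_H(f)$ by slides in $M'$. By Corollary \ref{slide}, $b'(f')$ lies in the exchange class of $b'(S_H(f))$. This pair $(b',S_H)$ is fixed, and so has a fixed place in the enumeration. This contradicts our choice.
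\end{proof}

\section{The case of split links}\label{Ssplit}

\begin{proof}[End of the proof of Theorem \ref{A}]
By \cite{BM4}, every braid with split closure lies in the exchange class of a split braid. An exchange move on one part of a split braid is a move \eqref{exch} on the whole. So every exchange class of $L$ contains a braid made of representations of the non-split factors of $L$, side by side. The class is determined by the strand numbers and the exchange classes of these parts. By the non-split case, the number of choices is bounded in terms of $n$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{param}]
Let $b(f)$ have split closure. Apply Lemma \ref{reduce} as long as possible. We claim that $M=X|\cU$ is then reducible.

Suppose it is not. Then $\cU$ is non-empty, and $X\setminus C$ is irreducible, where $C$ is the union of the holes. Choose an essential sphere $F\subset X$ with $p=|F\cap C|$ minimal. Then $p>0$, and $(*)$ holds with $Q=X$. Steps 2 and 3 of the proof of Lemma \ref{loose} use only these facts, the irreducibility of $M$, and that $F$ has fixed type. Applied with $\cY$ empty, they give a member satisfying (a), (b) or (c). So a further reduction is possible, a contradiction.

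An essential sphere in $M$ divides the strands and the members into two groups, each containing strands. The holes of a member do not link the components on the other side, and so enclose none of their strands. We obtain two diagrams on fewer strands. The sphere survives every regluing, so for all $f$ the closure of $b(f)$ is the split union of the closures of the two filled diagrams.

Repeat this with the two smaller diagrams, until all closures are non-split. Do the same for $b'(f')$. The non-split factors of the two links correspond by a fixed bijection. We apply the non-split case to each pair of factors, and compose the substitutions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The `if' part holds by the definition of an identity. There are countably many identities on at most $n$ strands. If no finite list suffices, choose for each $i$ two braids with isotopic closures that are not covered by the first $i$ identities. Their strand numbers and permutations are fixed. So they have the form $b(f)$ and $b'(f')$, for fixed diagrams with the single member $D$. By Proposition \ref{param}, one fixed identity covers them for infinitely many $i$. This is a contradiction.
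\end{proof}

\section{Examples, applications and problems}

Theorem \ref{A} bounds the failure of transverse simplicity in terms of the braid index $b(L)$ alone. Let $\overline{sl}(L)$ be the maximal self-linking number of $L$.

\begin{cor}\label{trans}
In the standard contact $3$-sphere, there are at most $N(b(L)+k)$ transverse links of type $L$ with self-linking number $\overline{sl}(L)-2k$, up to transverse isotopy.
\end{cor}

\begin{proof}
Every transverse link is a closed braid, and an $n$-braid of exponent sum $e$ has self-linking number $e-n$. Positive stabilizations and exchange moves preserve the transverse type \cite{BW}.

Take a braid for the given transverse link, and a minimal braid of $L$, of exponent sum $e_0$. Dynnikov and Prasolov \cite{DP} proved that $\overline{sl}(L)=e_0-b(L)$. They also proved that there is a third braid related, up to exchange classes, to the first by positive (de)stabilizations only, and to the second by negative ones only. For this braid,
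\[
e-n=\overline{sl}(L)-2k,\qquad e+n=e_0+b(L).
\]
So it has $n=b(L)+k$ strands, and Theorem \ref{A} applies.
\end{proof}

\begin{ex}
Neither restriction in Theorem \ref{A} can be dropped. Exchange classes cannot be replaced by conjugacy classes, by \cite{SS}. And $N(n)$ must be unbounded. Indeed, there are twist knots with arbitrarily many transverse representatives of maximal self-linking number \cite{ENV}, and Corollary \ref{trans} applies to them.
\end{ex}

\begin{ex}
Once the permutations of $\alpha$ and $\beta$ are fixed, all the iterated exchange moves $\alpha\beta\leftrightarrow\alpha\tau^m\beta\tau^{-m}$ of \cite{SS} form one identity. The variable $\tau^m$ occurs twice on one side, and not at all on the other. The blocks of a template cannot do this, and it is what allows Theorem \ref{B} to hold in one step. The $3$-braid flype
\[
\sigma_1^p\sigma_2^q\sigma_1^r\sigma_2^{\pm1}\ \longleftrightarrow\ \sigma_1^p\sigma_2^{\pm1}\sigma_1^r\sigma_2^q
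\]
gives one identity for each sign and each choice of parities of $p,q,r$.
\end{ex}

Our method leaves two questions open.

\begin{prob}
Find an explicit value of $N(n)$, and determine the growth of the smallest possible value.
\end{prob}

\begin{prob}
Write down a list of identities as in Theorem \ref{B} for $n=4$.
\end{prob}

\begin{thebibliography}{MTWS}

\bibitem[Ag]{Ag} I.~Agol, \emph{Bounds on exceptional Dehn filling}, Geom. Topol. \textbf{4} (2000), 431--449.

\bibitem[Al]{Al} J.~W.~Alexander, \emph{A lemma on systems of knotted curves}, Proc. Nat. Acad. Sci. USA \textbf{9} (1923), 93--95.

\bibitem[BS]{BS} D.~Bachman and S.~Schleimer, \emph{Distance and bridge position}, Pacific J. Math. \textbf{219} (2005), 221--235.

\bibitem[BF]{BF} J.~S.~Birman and E.~Finkelstein, \emph{Studying surfaces via closed braids}, J. Knot Theory Ramifications \textbf{7} (1998), 267--334.

\bibitem[BM1]{BM3} J.~S.~Birman and W.~W.~Menasco, \emph{Studying links via closed braids III: Classifying links which are closed $3$-braids}, Pacific J. Math. \textbf{161} (1993), 25--113.

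\bibitem[BM2]{BM4} J.~S.~Birman and W.~W.~Menasco, \emph{Studying links via closed braids IV: Composite links and split links}, Invent. Math. \textbf{102} (1990), 115--139; erratum, \textbf{160} (2005), 447--452.

\bibitem[BM3]{BM6} J.~S.~Birman and W.~W.~Menasco, \emph{Studying links via closed braids VI: A nonfiniteness theorem}, Pacific J. Math. \textbf{156} (1992), 265--285.

\bibitem[BM4]{MTWS} J.~S.~Birman and W.~W.~Menasco, \emph{Stabilization in the braid groups I: MTWS}, Geom. Topol. \textbf{10} (2006), 413--540.

\bibitem[BW]{BW} J.~S.~Birman and N.~C.~Wrinkle, \emph{On transversally simple knots}, J. Differential Geom. \textbf{55} (2000), 325--354.

\bibitem[Dy]{Dy} I.~Dynnikov, \emph{Arc-presentations of links: monotonic simplification}, Fund. Math. \textbf{190} (2006), 29--76.

\bibitem[DP]{DP} I.~Dynnikov and M.~Prasolov, \emph{Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions}, Trans. Moscow Math. Soc. \textbf{74} (2013), 97--144.

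\bibitem[ENV]{ENV} J.~B.~Etnyre, L.~L.~Ng and V.~V\'ertesi, \emph{Legendrian and transverse twist knots}, J. Eur. Math. Soc. \textbf{15} (2013), 969--995.

\bibitem[Ha]{Ha} K.~Hartshorn, \emph{Heegaard splittings of Haken manifolds have bounded distance}, Pacific J. Math. \textbf{204} (2002), 61--75.

\bibitem[It1]{It1} T.~Ito, \emph{A non-degenerate exchange move always produces infinitely many non-conjugate braids}, arXiv:1908.01485.

\bibitem[It2]{It2} T.~Ito, \emph{A quantitative Birman--Menasco finiteness theorem and its application to crossing number}, J. Topol. \textbf{15} (2022).

\bibitem[Jo]{Jo} K.~Johannson, \emph{Homotopy equivalences of $3$-manifolds with boundaries}, Lecture Notes in Math. \textbf{761}, Springer, 1979.

\bibitem[Li]{Li} T.~Li, \emph{Heegaard surfaces and the distance of amalgamation}, Geom. Topol. \textbf{14} (2010), 1871--1919.

\bibitem[MM1]{MM1} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999), 103--149.

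\bibitem[MM2]{MM2} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem[SS]{SS} R.~Shinjo and A.~Stoimenow, \emph{Exchange moves and braid representations of links}, arXiv:1103.2510.

\bibitem[Th]{Th} W.~P.~Thurston, \emph{Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. \textbf{6} (1982), 357--381.

\end{thebibliography}

\end{document}
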